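# On the fast solution of ill-conditioned kernel systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaussian process regression and radial basis function interpolation lead to a dense linear system $(K+\lambda I)\alpha=y$ on $n$ scattered points in $\mathbb R^d$. Multiplication by $K$ takes nearly linear time. Solving the system is harder, since $K$ is ill-conditioned, and nearly linear guarantees have required special kernels and evenly spread points. We give a deterministic solver that needs no assumption on the points. In every fixed dimension it reaches accuracy $\delta$ in $n\,\mathrm{polylog}(n/(\lambda\delta))$ operations for Gaussian, Matérn and rational quadratic kernels of any length scale.

The solver rests on the fact that regularization, however slight, makes the inverse local. For a Gaussian kernel the decay length of the inverse is the square root of the logarithm of the condition number, and this is sharp. We also obtain nearly linear algorithms for log-determinants and for thin plate spline interpolation.

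## 1 Introduction

Let $x_1,\dots,x_n$ be points in $\mathbb R^d$, let $k$ be a positive definite radial kernel with $k(0)=1$, and let $K_{pq}=k(|x_p-x_q|)$. Fitting data $y\in\mathbb R^n$ with this kernel means solving
$$A\alpha=y,\qquad A=K+\lambda I. \tag{1.1}$$
Here $\lambda$ is a noise variance or a regularization parameter, and it is often very small.

### 1.1 Kernel systems

The most common kernels are, up to a length scale, the Gaussian $e^{-r^2}$ and the Matérn and rational quadratic kernels of order $\nu>0$:
$$k_\nu(r)=\frac1{\Gamma(\nu)}\int_0^\infty s^{\nu-1}e^{-s}e^{-r^2/(4s)}\,ds,\qquad (1+r^2)^{-\nu}=\frac1{\Gamma(\nu)}\int_0^\infty s^{\nu-1}e^{-s}e^{-sr^2}ds. \tag{1.2}$$
All three are mixtures of Gaussians. By Schoenberg's theorem [20], every continuous radial kernel with $k(0)=1$ that is positive definite in all dimensions has the form
$$k(r)=\int_{[0,\infty)}e^{-tr^2}\,d\mu(t),\qquad \mu\ \text{a probability measure}. \tag{1.3}$$

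Since the fast Gauss transform [10], such matrices can be applied to a vector in nearly linear time when $d$ is fixed. The question we settle is whether (1.1) can be *solved* at a comparable cost, for arbitrary points and with only logarithmic dependence on $\lambda$ and on the accuracy. To our knowledge this was open for every $d\ge2$, even for the Gaussian.

### 1.2 Regularization and locality

Our starting point is the analysis of Fourier extensions by Adcock, Huybrechs and Martín-Vaquero [1]. Their matrices are exponentially ill-conditioned, because they come from a redundant system. They cut the spectrum at a tolerance, analyze the part above it, and charge the part below it to the tolerance. The regularized problem then behaves far better than the exact one, and the change occurs at a breakpoint that is only logarithmic in the tolerance.

In [1] this principle yields stability. We use it to obtain locality. Multiplying a Gaussian by an exponential weight rotates the phase of its Fourier transform, and thereby destroys positivity. If the weight varies slowly, however, positivity is lost only at frequencies where the transform is already below the tolerance. There the term $\lambda I$ absorbs the loss. Our first two conclusions are as follows.

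1. If $k$ is a positive sum of Gaussians of widths at most $\ell$, then for all points in any dimension,
$$|(A^{-1})_{pq}|\le\frac2\lambda\exp\Big(-\frac{|x_p-x_q|}{\ell\sqrt{\log(e+4\|K\|/\lambda)}}\Big)$$
(see §3.1).
2. For large $\|K\|/\lambda$, this decay length is optimal up to a factor that tends to $\pi$ (see §3.2).

### 1.3 Fast inversion

The kernels (1.2) contain Gaussians of every width, so conclusion 1 does not apply to them directly. It does apply to every partial sum of the mixture, taken from the narrow end. We therefore add the Gaussians one at a time, and show that each addition changes the inverse by a product of sparse matrices. Write $\mathcal L=\log(2n/(\lambda\delta))$, where $0<\lambda,\delta\le1$, and fix $d$ and $\nu$.

3. For Gaussian, Matérn and rational quadratic kernels, a matrix $B$ with $\|B-A^{-1}\|\le\delta$ can be constructed in $O(n\mathcal L^{7d+4})$ operations and applied in $O(n\mathcal L^{3d+2})$. The bounds do not depend on the points or the length scale (see §4 and §5.1).
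4. The same holds for every kernel (1.3), given a quadrature rule for $\mu$. In this case $\mathcal L$ also includes the logarithm of the ratio of the largest to the smallest distance between points (see §5.1).
5. The log-determinant of $A$ can be computed to accuracy $\delta$ in nearly linear time (see §5.2).
6. Interpolation ($\lambda=0$) with Matérn kernels, thin plate splines and other polyharmonic splines takes nearly linear time. The separation of the points enters only through its logarithm (see §5.3).

**Remark 1.1.** We count real arithmetic operations, comparisons, and evaluations of elementary functions and the integer part. The norms $\|\cdot\|$ and $\|\cdot\|_F$ are the spectral and Frobenius norms. The powers of $\mathcal L$ have not been optimized, and we make no claim about practical running times.

### 1.4 Relation to previous work

The closest results are those of Schäfer, Sullivan and Owhadi [19] and Schäfer, Katzfuss and Owhadi [17]. They prove nearly linear complexity for Green's functions of elliptic boundary value problems, with constants depending on how evenly the points are spread. In that setting their logarithmic factors are smaller than ours. Their theory covers neither analytic kernels nor arbitrarily clustered points. Angleitner, Faustmann and Melenk [3] show that inverses of polyharmonic interpolation matrices have accurate hierarchical approximations. That is an existence result, and it too relies on an underlying differential operator.

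For general points, the conjugate gradient method with a fast transform [10, 11] has an iteration bound of order $\sqrt{\|K\|/\lambda}$. Nyström methods [16] are fast only when the numerical rank of $K$ is small. Hierarchical direct solvers are nearly linear on the line [2], and cost about $n^{3/2}$ in the plane under assumptions on ranks [15]. Local preconditioners [5, 24] work well in practice, but we know of no nearly linear guarantee for them on arbitrary points.

The general decay bound for inverses of band matrices [9] gives a length proportional to the square root of the condition number. Conclusion 1 replaces the condition number by its logarithm. Decay for kernels of finite smoothness is studied in [12], and in statistics as the screening effect [22].

Several of our tools are standard:

- Conjugation by an exponential weight is due to Combes and Thomas [7].
- Gaussian sums and Gaussians on a grid are familiar approximation devices [6, 14].
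- Scale-by-scale use of the Woodbury identity appears in [2, 13].
- Recovery of sparse columns by colouring goes back to [8]; see also [18].

What is new is the locality theorem, and the resulting proof that the recursion stays sparse for all point sets.

### 1.5 Outline of the paper

Section 2 collects facts about Gaussian sums. Locality is proved in §3, the solver is constructed in §4, and §5 derives the consequences. A table of symbols follows the references.

## 2 Sums of Gaussians

This section reduces the kernel to finitely many Gaussians, and each Gaussian to a sparse factor.

### 2.1 Approximation of radial kernels

**Definition 2.1.** A *Gaussian sum* of length $J$ is a function
$$g(r)=\sum_{j=1}^Jw_je^{-r^2/\ell_j^2},\qquad w_j>0,\quad\sum_jw_j\le1,\quad 0<\ell_1\le\dots\le\ell_J.$$
We call $\ell_j$ the widths, and write $G_j$ for the kernel matrix of $e^{-r^2/\ell_j^2}$.

We shall use the following bound for the trapezoidal rule [23, Thm. 5.1]. Suppose that $F$ is analytic in the strip $|\operatorname{Im}u|<a$, tends to zero uniformly at infinity there, and satisfies $\int_{\mathbb R}|F(u+iv)|\,du\le I_0$ for $|v|<a$. Then
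$$\Big|h\sum_{m\in\mathbb Z}F(mh)-\int_{\mathbb R}F\Big|\le\frac{2I_0}{e^{2\pi a/h}-1}. \tag{2.1}$$

**Lemma 2.2.** *Let $k$ be either kernel in (1.2), with $\nu$ fixed, and let $0<\epsilon\le\frac12$. In $O(\log^2(1/\epsilon))$ operations one can compute a Gaussian sum $g$ of length $O(\log^2(1/\epsilon))$ with $|k-g|\le\epsilon$ on $[0,\infty)$.*

*Proof.* Substituting $s=e^u$ gives $k(r)=\int_{\mathbb R}F$, where
$$F(u)=\Gamma(\nu)^{-1}\exp(\nu u-e^u-t(u)r^2)$$
and $t(u)$ is $e^{-u}/4$ or $e^u$. For $|v|<\pi/4$ we have $|F(u+iv)|\le\Gamma(\nu)^{-1}\exp(\nu u-e^u/\sqrt2)$. Thus (2.1) holds with $I_0=2^{\nu/2}$, uniformly in $r$, and a step $h\asymp1/\log(1/\epsilon)$ gives error at most $\epsilon/4$.

Since $F(u)\le C_\nu e^{-\min(\nu,1)|u|}$ for real $u$, the nodes with $|u|>C\log(1/\epsilon)$ contribute at most $\epsilon/4$. The other nodes give a positive combination of Gaussians with error at most $\epsilon/2$. Setting $r=0$ shows that its total weight is at most $1+\epsilon/2$. Divide by this number. ∎

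**Lemma 2.3.** *Let $k$ be as in (1.3), $0<\sigma\le\Delta$ and $0<\epsilon\le\frac12$. There is a Gaussian sum $g$ of length $O(\log(1/\epsilon)\log(\Delta/(\sigma\epsilon)))$ with $|k-g|\le\epsilon$ on $\{0\}\cup[\sigma,\Delta]$.*

*Proof.* Let $t_0=\epsilon/\Delta^2$, and let $t_1$ be the first number $2^it_0$ that exceeds $\sigma^{-2}\log(1/\epsilon)$. Move the mass of $[0,t_0)$ to $t_0$ and that of $[t_1,\infty)$ to $t_1$. For the stated $r$, the error is at most $\epsilon$ per unit mass.

On each remaining interval $[T,2T)$, replace $\mu$ by its $m$-point Gauss rule, unless it is already supported on at most $m$ points there. The rule has positive weights and is exact to degree $2m-1$. The function $t\mapsto e^{-tr^2}$ is bounded by one on the disc $|t-3T/2|\le3T/2$. Its Taylor polynomial of degree $2m-1$ therefore has error at most $\frac32 9^{-m}$ on the interval. The quadrature error is at most $3\cdot9^{-m}$ per unit mass, so $m=O(\log(1/\epsilon))$ suffices. ∎

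### 2.2 A redundant system of Gaussians

Given a width $\ell$ and an integer $L$, let $h=\ell/\sqrt L$ and
$$\psi_z(x)=\Big(\frac2{\sqrt{\pi L}}\Big)^{d/2}e^{-2|x-hz|^2/\ell^2},\qquad z\in\mathbb Z^d.$$
Let $\psi^0_z(x)=\psi_z(x)$ if $|x-hz|_\infty\le Lh$, and $\psi_z^0(x)=0$ otherwise. The grid is much finer than the width, so this system is highly redundant.

**Lemma 2.4.** *If $e^L\ge100d$, then for all $x,x'\in\mathbb R^d$,*
$$\sum_z\psi^0_z(x)^2\le2,\qquad\Big|\sum_z\psi^0_z(x)\psi^0_z(x')-e^{-|x-x'|^2/\ell^2}\Big|\le e^{-L}.$$

*Proof.* Take $\ell=1$, and let $c=(x+x')/2$. We have $2|x-hz|^2+2|x'-hz|^2=|x-x'|^2+4|c-hz|^2$. Poisson summation then gives
$$\sum_z\psi_z(x)\psi_z(x')=e^{-|x-x'|^2}\prod_{i=1}^d\vartheta(c_i),\qquad\vartheta(t)=\sum_{m\in\mathbb Z}e^{-\pi^2m^2L/4}e^{2\pi imt/h}.$$
Since $|\vartheta-1|\le3e^{-2L}$, the product differs from one by at most $6de^{-2L}$. This proves the first bound. In one variable,
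$$\frac{2h}{\sqrt\pi}\sum_{|t-hz|>\sqrt L}e^{-4(t-hz)^2}\le e^{-3L}\frac2{\sqrt\pi}(h+\sqrt\pi)\le4e^{-3L}.$$
Hence $\sum_z(\psi_z(x)-\psi^0_z(x))^2\le8de^{-3L}$. By the Cauchy–Schwarz inequality, the total error is at most $6de^{-2L}+8\sqrt d\,e^{-3L/2}\le e^{-L}$. ∎

## 3 Locality of the regularized inverse

We now prove conclusions 1 and 2.

### 3.1 Decay of the entries

**Theorem 3.1.** *Let $K$ be the kernel matrix of a Gaussian sum with widths at most $\ell$. Let $\lambda>0$, $A=K+\lambda I$ and $\Lambda=\log(e+4\|K\|/\lambda)$. Then*
$$|(A^{-1})_{pq}|\le\frac2\lambda\exp\Big(-\frac{|x_p-x_q|}{\ell\sqrt\Lambda}\Big).$$

*Proof.* Fix $a\in\mathbb R^d$ with $|a|=1/(\ell\sqrt\Lambda)$, and let $D=\operatorname{diag}(e^{a\cdot x_p})$. Consider one term of the sum, and put $s=\ell_j|a|\le\Lambda^{-1/2}\le1$.

Let $\xi$ be a centred normal vector with covariance $2\ell_j^{-2}I$, so that $\mathbb E\,e^{i\xi\cdot x}=e^{-|x|^2/\ell_j^2}$. The variable $\theta=\ell_j^2\,a\cdot\xi/2$ has variance $s^2/2$. Completing the square gives
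$$e^{a\cdot x}e^{-|x|^2/\ell_j^2}=e^{s^2/4}\,\mathbb E\big[e^{-i\theta}e^{i\xi\cdot x}\big].$$
For $u\in\mathbb R^n$, write $\hat u(\xi)=\sum_pu_pe^{i\xi\cdot x_p}$. Then
$$u^\top DG_jD^{-1}u=e^{s^2/4}\,\mathbb E\big[\cos\theta\;|\hat u(\xi)|^2\big]. \tag{3.1}$$

We split the frequencies at the breakpoint $|\theta|=\pi/2$. Below it the cosine is nonnegative, and above it $e^{(\theta^2-\pi^2/4)/(2s^2)}\ge1$. Since $\pi^2/(8s^2)\ge\Lambda$, it follows that
$$\cos\theta\ge-e^{-\Lambda}e^{\theta^2/(2s^2)}\qquad\text{for all }\theta. \tag{3.2}$$
Multiplying the density of $\xi$ by $e^{\theta^2/(2s^2)}$ doubles the variance in the direction $a$, and multiplies the mass by $\sqrt2$. Therefore
$$\mathbb E\big[e^{\theta^2/(2s^2)}e^{i\xi\cdot x}\big]=\sqrt2\exp\Big(-\frac{|x|^2+(a\cdot x)^2/|a|^2}{\ell_j^2}\Big),$$
which lies between $0$ and $\sqrt2\,e^{-|x|^2/\ell_j^2}$.

Let $|u|$ be the vector with entries $|u_p|$. Since $\sqrt2\,e^{1/4}<2$, (3.1) and (3.2) give
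$$u^\top DG_jD^{-1}u\ge-2e^{-\Lambda}\,|u|^\top G_j|u|.$$
Multiplying by $w_j$ and summing, we obtain
$$u^\top DAD^{-1}u\ge\big(\lambda-2e^{-\Lambda}\|K\|\big)\|u\|^2\ge\frac\lambda2\|u\|^2.$$
Thus $\|DA^{-1}D^{-1}\|\le2/\lambda$. In particular, $e^{a\cdot(x_p-x_q)}|(A^{-1})_{pq}|\le2/\lambda$. Now choose $a$ in the direction of $x_p-x_q$. ∎

The bound involves neither the separation of the points nor the number of Gaussians. It also does not depend on how narrow the other Gaussians are. This last property allows the recursion of §4.

### 3.2 Sharpness

**Proposition 3.2.** *Let $d=1$, $k(r)=e^{-r^2}$, $\kappa_0>1$ and $b>\pi/\sqrt{\log\kappa_0}$. Let $h>0$ be sufficiently small, and set $\lambda=\sqrt\pi/(h\kappa_0)$. For the point sets $\{mh:|m|\le m_0\}$ we have $\|K\|/\lambda\le2\kappa_0$. However, no bound $|(A^{-1})_{pq}|\le Ce^{-b|x_p-x_q|}$ holds with $C$ independent of $m_0$.*

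*Proof.* The row sums of $K$ are at most $1+\sqrt\pi/h$, which gives the first claim. The matrices $A$ are finite sections of a positive definite convolution operator on $\ell^2(\mathbb Z)$. Its symbol is the entire function
$$f(\xi)=\lambda+\sum_me^{-m^2h^2}e^{imh\xi}=\frac{\sqrt\pi}h\Big(\kappa_0^{-1}+\sum_me^{-(\xi-2\pi m/h)^2/4}\Big).$$
By convergence of the Galerkin method, the entries of $A^{-1}$ tend to the Fourier coefficients of $1/f$ as $m_0\to\infty$. The supposed bound would therefore make $1/f$ analytic in $|\operatorname{Im}\xi|<b$.

As $h\to0$, the expression in brackets tends locally uniformly to $\kappa_0^{-1}+e^{-\xi^2/4}$. This vanishes at $\xi_0=2\sqrt{\log\kappa_0+i\pi}$, and $0<\operatorname{Im}\xi_0\le\pi/\sqrt{\log\kappa_0}<b$. By Hurwitz's theorem, $f$ has a zero in the strip for small $h$, a contradiction. ∎

Hence the decay length is unbounded as the regularization is removed, although it grows very slowly.

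## 4 The fast inverse

Throughout this section $K$ is the matrix of a Gaussian sum of length $J$, and $0<\lambda,\delta\le1$. The case $\lambda>1$ reduces to $\lambda=1$ on dividing $A$ by $\lambda$. We set
$$\kappa=\frac{10n}\lambda,\qquad L=\Big\lceil\log\frac{9dJ^2\kappa^{11}}\delta\Big\rceil,\qquad\tau=e^{-L},\qquad R=L^2+2L. \tag{4.1}$$

**Theorem 4.1.** *There is an absolute constant $C$ with the following property. For any $n$ points in $\mathbb R^d$, the algorithm of §4.2 uses at most $nJ^2(CL)^{7d}$ operations, and returns sparse factors of a symmetric matrix*
$$B=\lambda^{-1}I-\sum_{j=1}^J\tilde W_j\tilde N_j\tilde W_j^\top,\qquad\|B-A^{-1}\|\le\delta.$$
*A product $By$ then costs at most $nJ(CL)^{3d}$ operations, and an entry of $B$ at most $J(CL)^{4d}$.*

The proof occupies §4.1–§4.4.

### 4.1 The exact recursion

Let $h_j=\ell_j/\sqrt L$, and let $Z_j$ be the set of $z\in\mathbb Z^d$ such that $|x_p-h_jz|_\infty\le Lh_j$ for some $p$. Define $U_j\in\mathbb R^{n\times Z_j}$ by $(U_j)_{pz}=\sqrt{w_j}\,\psi_z^0(x_p)$, using the system of §2.2 with width $\ell_j$. For $0\le j\le J$, put
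$$A_j=\lambda I+\sum_{i\le j}w_iG_i,\qquad\hat A_j=\lambda I+\sum_{i\le j}U_iU_i^\top.$$
Lemma 2.4 gives $\|\hat A_j-A_j\|\le n\tau$ and
$$\|U_j\|_F^2\le2n\le\kappa,\qquad\lambda I\preceq\hat A_j\preceq\kappa I,\qquad\|\hat A_j^{-1}-A_j^{-1}\|\le n\tau/\lambda^2. \tag{4.2}$$
Now define
$$W_j=\hat A_{j-1}^{-1}U_j,\qquad M_j=I+U_j^\top W_j,\qquad N_j=M_j^{-1}.$$
The Woodbury identity, applied to $\hat A_j$ and to $M_j$, yields
$$\hat A_j^{-1}=\hat A_{j-1}^{-1}-W_jN_jW_j^\top,\qquad N_j=I-U_j^\top\hat A_j^{-1}U_j. \tag{4.3}$$
Both $W_j$ and $N_j$ are thus expressed through inverses that involve only widths up to $\ell_j$.

**Lemma 4.2.** *Fix $j\ge1$. For $i\in\{j-1,j\}$ there is a matrix $S_i$ with $\|\hat A_i^{-1}-S_i\|\le\kappa^2\tau$, whose $(p,q)$ entry vanishes whenever $|x_p-x_q|_\infty>L^2h_j$.*

*Proof.* Let $S_i$ be $A_i^{-1}$ with those entries set to zero. If $i=0$, nothing is removed. Otherwise apply Theorem 3.1 with $\ell=\ell_j$, noting that $\Lambda\le\log\kappa\le L$. Since $L^2h_j=L^{3/2}\ell_j$, each removed entry is at most $2\tau/\lambda$ in modulus. By (4.2), the total error is at most $2n\tau/\lambda+n\tau/\lambda^2\le\kappa^2\tau$. ∎

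### 4.2 The numerical recursion

Start with $B_0=\lambda^{-1}I$. For $j=1,\dots,J$ we perform four steps, dropping the index $j$ from $U$, $Z$ and $h$.

Let $\mathbf e_z$ be a coordinate vector, and let $\chi_z$ be the coordinate projection onto $\{p:|x_p-hz|_\infty\le Rh\}$. Partition $Z$ into *colours*, which are the residue classes modulo $2R+1$ in each coordinate. For distinct $z$ of the same colour, the projections $\chi_z$ have disjoint supports.

1. Let $B'=2B_{j-1}-B_{j-1}\hat A_{j-1}B_{j-1}$. This matrix is applied to vectors but never formed. For each colour $c$, compute $B'u_c$, where $u_c=\sum_{z\in c}U\mathbf e_z$. For $z\in c$, set $\tilde W\mathbf e_z=\chi_zB'u_c$.
2. Form $\tilde M=I+\frac12(U^\top\tilde W+\tilde W^\top U)$.
3. For each $z\in Z$, solve the principal subsystem of $\tilde Mv=\mathbf e_z$ on the indices $\{z'\in Z:|z'-z|_\infty\le R\}$. Extend the solution by zero, and take it as column $z$ of a matrix $Y$. Set $\tilde N=\frac12(Y+Y^\top)$.
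4. Store $\tilde W_j=\tilde W$ and $\tilde N_j=\tilde N$, so that $B_j=B_{j-1}-\tilde W\tilde N\tilde W^\top$.

The output is $B=B_J$. The matrix $B'$ is one step of Newton's iteration for the inverse. Its role is to prevent errors from being multiplied from one width to the next.

### 4.3 Analysis of the error

Let $\eta_j=\|B_j-\hat A_j^{-1}\|$.

**Lemma 4.3.** *Let $\beta=\kappa\eta_{j-1}^2+2\kappa^2\tau$, and suppose that $\kappa\beta\le\frac12$. Then the systems in step 3 are positive definite, and $\eta_j\le\eta_{j-1}+\kappa^4\beta$.*

*Proof.* We write $W,M,N$ for $W_j,M_j,N_j$, and treat the two factors in turn.

Consider first $\tilde W$. The identity
$$\hat A_{j-1}^{-1}-B'=(\hat A_{j-1}^{-1}-B_{j-1})\hat A_{j-1}(\hat A_{j-1}^{-1}-B_{j-1})$$
and Lemma 4.2 show that $E=B'-S_{j-1}$ satisfies $\|E\|\le\kappa\eta_{j-1}^2+\kappa^2\tau$.

The vector $S_{j-1}U\mathbf e_z$ is supported on points within $(L^2+L)h$ of $hz$ in the maximum norm. Hence $\chi_zS_{j-1}u_c=S_{j-1}U\mathbf e_z$ for $z\in c$. It follows that column $z$ of $\tilde W-S_{j-1}U$ is $\chi_zEu_c$. By disjointness of supports,
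$$\sum_{z\in c}\|\chi_zEu_c\|^2\le\|E\|^2\|u_c\|^2=\|E\|^2\sum_{z\in c}\|U\mathbf e_z\|^2.$$
Summing over the colours gives $\|\tilde W-S_{j-1}U\|_F\le\|E\|\,\|U\|_F$. Using Lemma 4.2 once more, we find
$$\|\tilde W-W\|_F\le(\|E\|+\kappa^2\tau)\|U\|_F\le\kappa^{1/2}\beta. \tag{4.4}$$

Next consider $\tilde N$. We have $I\preceq M\preceq(1+2n/\lambda)I$, and (4.4) gives $\|\tilde M-M\|_F\le\kappa\beta\le\frac12$. Therefore
$$\tfrac12I\preceq\tilde M\preceq\kappa I,\qquad\|\tilde M^{-1}-N\|_F\le2\kappa\beta.$$
In particular, the principal submatrices of $\tilde M$ are positive definite.

Let $N^0=I-U^\top S_jU$. Its $(z,z')$ entry vanishes when $|z-z'|_\infty>R$. By (4.3) and Lemma 4.2, $\|N-N^0\|_F\le\kappa^3\tau\le\kappa\beta$. Hence $\|\tilde M^{-1}-N^0\|_F\le3\kappa\beta$.

The vector $Y\mathbf e_z$ is the best approximation to $\tilde M^{-1}\mathbf e_z$, in the norm induced by $\tilde M$, among vectors supported within distance $R$ of $z$. One such vector is $N^0\mathbf e_z$. Since $\tilde M$ has condition number at most $2\kappa$,
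$$\|(Y-\tilde M^{-1})\mathbf e_z\|\le\sqrt{2\kappa}\,\|(N^0-\tilde M^{-1})\mathbf e_z\|.$$
We square and sum over $z$. As $N$ is symmetric and $\kappa\ge10$, this gives
$$\|\tilde N-N\|_F\le\|Y-N\|_F\le3\sqrt2\,\kappa^{3/2}\beta+2\kappa\beta\le5\kappa^{3/2}\beta. \tag{4.5}$$

Finally, $\|N\|\le1$ and $\|W\|\le\sqrt{2n}/\lambda\le\kappa/5$. By (4.4), $\|\tilde W\|\le\kappa/2$. Thus
$$\begin{aligned}\|\tilde W\tilde N\tilde W^\top-WNW^\top\|&\le\|\tilde W\|^2\|\tilde N-N\|+(\|\tilde W\|+\|W\|)\|\tilde W-W\|\\&\le\tfrac54\kappa^{7/2}\beta+\kappa^{3/2}\beta\le\kappa^4\beta.\end{aligned}$$
The result now follows from (4.3). ∎

We claim that $\eta_j\le3j\kappa^6\tau$ for all $j$. This is clear for $j=0$. Suppose that it holds for $j-1$. Since $9J^2\kappa^{11}\tau\le\delta\le1$ by (4.1), we have
$$\kappa\eta_{j-1}^2\le9J^2\kappa^{13}\tau^2\le\kappa^2\tau.$$
So $\beta\le3\kappa^2\tau\le1/(2\kappa)$, and Lemma 4.3 completes the induction. Together with (4.2), the claim gives
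$$\|B-A^{-1}\|\le3J\kappa^6\tau+\kappa^2\tau\le\delta.$$

### 4.4 Analysis of the cost

Let $P=(2R+1)^d$ and $Q=(2L+1)^d$. Every row of $U_j$ has at most $Q$ nonzero entries, so $|Z_j|\le nQ$. Every row of $\tilde W_j$ or $\tilde N_j$ has at most $P$ nonzero entries. A column of $\tilde W_j$ may be dense if the points cluster, but only the row counts are needed.

Applying $B_j$ or $\hat A_j$ to a vector therefore takes $O(JnPQ)$ operations. An entry of $B$ takes $O(JP^2)$. For each $j$, the costs of the construction are as follows.

- Step 1 has at most $P$ colours, and costs $O(JnP^2Q)$.
- Step 2 is a sum of $n$ sparse outer products, and costs $O(nPQ)$.
- Step 3 solves at most $nQ$ systems of size at most $P$, and costs $O(nQP^3)$.

Building the index sets and locating entries requires $O(nQP^2)$ operations on balanced search trees. Each costs $O(d\log(nPQ))=O(d^2L)$. Evaluating the entries of $U_j$ costs $O(dnQ)$. Since $P\le(CL)^{2d}$ and $Q\le(CL)^d$, summing over $j$ gives the stated bounds. This proves Theorem 4.1. ∎

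**Remark 4.4.** The matrix $B$ has hierarchical structure. Let $X$ and $X'$ be disjoint sets of indices such that, in the maximum norm, the diameter of the points in $X$ is at most their distance to those in $X'$. The $j$th term of $B$ vanishes on $X\times X'$ unless this distance is at most $3Rh_j$. In that case the rows of $\tilde W_j$ indexed by $X$ meet at most $(5R+1)^d$ columns. Hence the block of $A^{-1}$ on $X\times X'$ is within $\delta$ of a matrix of rank at most $J(5R+1)^d$.

## 5 Regression, determinants and interpolation

We now establish conclusions 3–6. Unless stated otherwise, implied constants depend only on $d$ and $\nu$.

### 5.1 Regularized systems

**Theorem 5.1.** *Let $0<\lambda,\delta\le1$.*

*(a) Let $k$ be a Gaussian, Matérn or rational quadratic kernel of any length scale, and let $\mathcal L=\log(2n/(\lambda\delta))$. For any points, a symmetric $B$ with $\|B-(K+\lambda I)^{-1}\|\le\delta$ can be constructed in $O(n\mathcal L^{7d+4})$ operations. It can be applied in $O(n\mathcal L^{3d+2})$ operations, and its diagonal can be computed in $O(n\mathcal L^{4d+2})$.*

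*(b) Let $k$ be any kernel (1.3), and let the nonzero distances between points lie in $[\sigma,\Delta]$. Given the Gaussian sum of Lemma 2.3, the same bounds hold with $\mathcal L=\log(2n\Delta/(\sigma\lambda\delta))$.*

*Proof.* Apply Lemma 2.2 or 2.3 with $\epsilon=\lambda^2\delta/(2n)$, unless $k$ is already a Gaussian. A change of length scale merely rescales the widths. We obtain a Gaussian sum of length $J=O(\mathcal L^2)$ whose matrix $K'$ satisfies $\|K-K'\|\le n\epsilon$. Both matrices are positive semidefinite, so
$$\|(K+\lambda I)^{-1}-(K'+\lambda I)^{-1}\|\le n\epsilon/\lambda^2=\delta/2.$$
Now apply Theorem 4.1 to $K'$ with accuracy $\delta/2$. Here $L=O(\mathcal L)$. ∎

**Remark 5.2.** The constant in Theorem 4.1 is absolute, and Lemma 2.2 does not involve $d$. If $\lambda,\delta\ge n^{-O(1)}$, the cost in (a) is therefore $n^{1+o(1)}$ whenever $d=o(\log n/\log\log n)$. Some restriction on $d$ is to be expected, in view of the conditional quadratic lower bounds of [4] for high accuracy in high dimensions.

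### 5.2 Determinants

**Corollary 5.3.** *In the setting of Theorem 5.1(a), $\log\det A$ can be computed to absolute error $\delta$ in $O(n\mathcal L^{7d+6})$ operations.*

*Proof.* Each eigenvalue $x$ of $A$ lies in $[\lambda,2n]$, and
$$\log x=\int_{\mathbb R}F_x(u)\,du,\qquad F_x(u)=\frac{e^u}{1+e^u}-\frac{e^u}{x+e^u}=\frac{(x-1)e^u}{(1+e^u)(x+e^u)}.$$
If $c>0$ and $\operatorname{Re}\zeta\ge0$, then $|c+\zeta|\ge(c+|\zeta|)/\sqrt2$. Hence for $|v|<\pi/2$,
$$|F_x(u+iv)|\le2|F_x(u)|\le(4n/\lambda)e^{-|u|}.$$
By (2.1), the trapezoidal rule with step $\asymp1/\mathcal L$ and nodes $|u|\le C\mathcal L$ gives every $\log x$ to within $\delta/(2n)$.

Sum this rule over the eigenvalues. It remains to evaluate $\operatorname{tr}(A+e^uI)^{-1}$ at $O(\mathcal L^2)$ nodes, each to accuracy $e^{-C'\mathcal L}$. Theorem 5.1 does so, after rescaling if $\lambda+e^u>1$. ∎

### 5.3 Interpolation

Suppose that $n\ge2$ and that the points are at least $\sigma$ apart. Let $T=\sigma^{-2}\log(2n)$. For $t\ge T$, the matrix of $e^{-tr^2}$ has off-diagonal entries at most $1/(2n)$, and so is bounded below by $\frac12I$. Any kernel (1.3) therefore satisfies
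$$K\succeq\tfrac12\,\mu([T,\infty))\,I. \tag{5.1}$$

To define polyharmonic splines, fix $\nu>0$ and let $m=\lfloor\nu\rfloor+1$. Let $\phi(r)$ be a multiple of $r^{2\nu}\log r$ if $\nu$ is an integer, and of $r^{2\nu}$ otherwise. We normalize it so that $\varphi(s)=\phi(\sqrt s)$ satisfies
$$(-1)^m\varphi^{(m)}(s)=\Gamma(m-\nu)s^{\nu-m}.$$
The thin plate spline is the case $\nu=1$.

Let $\Phi$ be the kernel matrix of $\phi$. Let $\mathcal N\subset\mathbb R^n$ be the orthogonal complement of the sampled polynomials of degree less than $m$, with orthogonal projection $\Pi$. The interpolant of $y$ is $\sum_p\alpha_p\phi(|x-x_p|)$ plus such a polynomial, where
$$\alpha\in\mathcal N,\qquad\Pi\Phi\alpha=\Pi y. \tag{5.2}$$

**Theorem 5.4.** *Let $0<\delta\le1$. In each of the following cases, the coefficients $\alpha$ can be computed with error at most $\delta\|y\|$ in $O(n\mathcal L^{7d+4})$ operations.*

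*(a) $K\alpha=y$ for the Matérn kernel $k_\nu(r/\ell)$, with $\mathcal L=\log(2n(1+\ell/\sigma)/\delta)$.*

*(b) The system (5.2), for points of diameter at most one, with $\mathcal L=\log(2n/(\sigma\delta))$.*

*Proof.* For (a), rescale so that $\ell=1$. By (1.2), $\mu([T,\infty))\ge c_\nu\min(1,T^{-\nu})$. Thus (5.1) gives $K\succeq\gamma I$ with $\gamma\le1$ and $\log(1/\gamma)=O(\mathcal L)$. Since $\|K^{-1}-(K+\lambda I)^{-1}\|\le\lambda/\gamma^2$, it suffices to use Theorem 5.1 with $\lambda=\gamma^2\delta/2$ and accuracy $\delta/2$.

For (b) we use a quantitative form of the known fact that polyharmonic splines are flat limits of Matérn kernels [21]. For $0<t_0\le1$, let
$$F(s)=\int_0^\infty e^{-ts-t_0/t}\,t^{-\nu-1}dt=\Gamma(\nu)\,t_0^{-\nu}\,k_\nu(2\sqrt{t_0s}),$$
and let $H_{pq}=F(|x_p-x_q|^2)$. Put $\theta=(m-\nu)/2\in(0,\frac12]$. Since $1-e^{-x}\le x^\theta$ for $x\ge0$,
$$0\le(-1)^m(\varphi-F)^{(m)}(s)=\int_0^\infty e^{-ts}(1-e^{-t_0/t})\,t^{m-\nu-1}dt\le\Gamma(\theta)(t_0/s)^\theta.$$
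Integrate $m$ times from zero. On $[0,1]$, the function $\varphi-F$ is then a polynomial of degree less than $m$, plus a remainder bounded by $2\Gamma(\theta)t_0^\theta$.

Every monomial in the expansion of $|x-x'|^{2i}$, $i<m$, has degree less than $m$ in $x$ or in $x'$. The polynomial part is therefore removed by $\Pi$, and
$$\|\Pi(\Phi-H)\Pi\|\le2n\Gamma(\theta)t_0^\theta. \tag{5.3}$$
As $t_0\le1\le T$, the argument for (5.1) gives $H\succeq\gamma I$ with $\gamma=T^{-\nu}/(2e\nu)$. Letting $t_0\to0$ shows that $\Pi\Phi\Pi\succeq\gamma I$ on $\mathcal N$.

Now let $\eta=\frac12\min(\gamma,\gamma^2\delta)$. Choose $t_0=e^{-O(\mathcal L)}$ so that the right side of (5.3) is at most $\eta/2$. The matrix $H$ is a multiple of a Matérn matrix, and $\|H\|\le e^{O(\mathcal L)}$. Apply Theorem 5.1 to $H+\frac\eta4I$, after rescaling, with accuracy $e^{-C\mathcal L}$. For large enough $C$, this gives a positive definite $B$ with $\|B^{-1}-H\|\le\eta/2$. Hence $\|\Pi(B^{-1}-\Phi)\Pi\|\le\eta$.

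Let the $O(1)$ columns of $V$ be an orthonormal basis of $\mathcal N^\perp$, computed in $O(n)$ operations. The vector
$$\tilde\alpha=By-BV(V^\top BV)^{-1}V^\top By$$
lies in $\mathcal N$ and satisfies $\Pi B^{-1}\tilde\alpha=\Pi y$. Comparing with (5.2), we obtain $\|\tilde\alpha-\alpha\|\le2\eta\gamma^{-2}\|y\|\le\delta\|y\|$. Computing $\tilde\alpha$ requires $O(1)$ products with $B$. ∎

## 6 Conclusions and challenges

In fixed dimension, regularized systems with the standard radial kernels can be solved as quickly as their matrices can be applied, up to logarithmic factors, wherever the points lie. The mechanism is the one that stabilizes Fourier extensions in [1]: the part of the spectrum that causes the difficulty lies below the tolerance.

The first remaining challenge is practical. Our powers of the logarithm are large, and the largest comes from solving a separate dense system for every column in step 3. Sharing work between neighbouring columns should reduce it. We have also not carried out a rounding error analysis. The errors in §4.3 accumulate only additively, which suggests that $O(\mathcal L)$ digits suffice in fixed dimension, but this is not proved here.

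The second concerns other kernels. Theorem 3.1 uses the gradual decay of the Gaussian's Fourier transform. It says nothing about kernels with a sharp spectral cutoff, such as the prolate kernel of [1]. Nor does it cover observations of derivatives or local averages, on which the exponential weight no longer acts diagonally.

## Symbols

| Symbol | Section | Description |
|---|---|---|
| $K$, $A$, $\lambda$ | 1 | Kernel matrix, regularized matrix, regularization parameter |
| $\delta$, $\mathcal L$ | 1.3 | Target accuracy and logarithmic cost factor |
| $J$, $w_j$, $\ell_j$, $G_j$ | 2.1 | Length, weights, widths and matrices of a Gaussian sum |
| $\psi_z$, $\psi_z^0$ | 2.2 | Gaussians on a grid and their truncations |
| $\Lambda$ | 3.1 | $\log(e+4\Vert K\Vert/\lambda)$ |
| $\kappa$, $L$, $\tau$, $R$ | 4 | Norm bound, precision parameter, tolerance, truncation radius |
| $U_j$, $\hat A_j$ | 4.1 | Sparse factors and their regularized partial sums |
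| $W_j$, $M_j$, $N_j$ | 4.1 | Matrices of the exact recursion |
| $\tilde W_j$, $\tilde N_j$, $B_j$ | 4.2 | Computed factors and approximate inverses |
| $\sigma$, $\Delta$ | 5.1 | Separation and diameter of the points |
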